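\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]

\newcommand{\ult}{\operatorname{ult}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\re}{{\restriction}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\IG}{\mathcal{IG}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ZFC}{\mathrm{ZFC}}

\title{A short way not to lose an iteration game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Andretta and Steel proved that player $I$ has no winning strategy in the
continuously coded iteration game $\G^+(M)$, when $M$ is a countable
premouse elementarily embeddable in some $V_\eta$. We give a short proof,
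consisting of one application of Zorn's lemma and one reflection through an
extender. It shows more: $I$ has no winning strategy in the full game of
length $\omega_1+1$ for normal trees on $M$, with no closure assumption on
the extenders.
\end{abstract}

\section{Introduction}

The basic source of wellfounded branches for iteration trees is a theorem of
Martin and Steel \cite[Theorem 4.3]{MS}: if a countable premouse $M$ embeds
elementarily in $V_\eta$, then a countable plus-2 tree on $M$ has a maximal
branch whose model embeds in $V_\eta$ again. That branch need not be cofinal,
whereas player $II$ in an iteration game has to supply cofinal branches.
Andretta and Steel \cite{AS} got past this difficulty for a game $\G^+(M)$ of
variable countable length, played with $2^{\aleph_0}$-closed extenders. Their
main theorem \cite[Theorem 5.1]{AS} says that, for such $M$, player $I$ has
no winning strategy in $\G^+(M)$.

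Their proof develops a theory of pseudo-iteration trees and their finite
supports, shows that a tree searching for a defeat of $I$'s strategy is
wellfounded, and uses the ranks of its nodes to build an infinite sequence of
enlargements whose last models descend in $\in$. Later work of Andretta,
Neeman and Steel \cite{ANS} and of Neeman \cite{N} obtains iterability for
fine structural mice satisfying smallness conditions. We know of no other
proof of the theorem on $\G^+(M)$.

The proof given here needs none of that machinery. From a winning strategy
for $I$ we define a partial order whose elements are positions, each with an
embedding of its last model. Zorn's lemma gives a maximal element, and the
single extender that $I$ plays next shows that it is not maximal. Neither the
continuous coding nor the closure of the extenders is used, so we obtain the
result for the full game of length $\omega_1+1$ (Theorem \ref{full}). As in
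\cite{AS}, the argument refutes a strategy for $I$ and does not produce one
for $II$. We do not treat the other result of \cite{AS}, which gives $II$ a
winning strategy in a weaker game.

Several devices in the proof are old. Embedding the earlier models of a tree
into Skolem hulls, using the strength of an extender to put such a hull in
its ultrapower, and finding countable maps there by absoluteness all come
from the enlargements of \cite{MS}, and are used in \cite{AS}. Reflecting
hulls below the critical point is also the method of \cite[\S9]{S}, and the
map $\psi$ of \S6 is the usual realization of an ultrapower by countable
completeness. What we believe to be new is Definition \ref{cert}. It asks
the earlier embeddings to be maximal in smaller copies of the very order
being defined, and this replaces all the ordinal bookkeeping.

We work in $\ZFC$ and assume only the elementary facts about extenders
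recalled in \S3. No iterability theorem is used. The games are defined in
\S2, and the proof takes up \S\S4--6.

\section{Iteration games}

We follow the conventions of \cite{AS}. A (coarse) \emph{premouse} is a
transitive power admissible set $R$, with a distinguished ordinal
$\delta(R)\in R$, in which choice and comprehension hold, and collection
holds for domains contained in $V_{\delta(R)}$. We write $V^R_\xi$ for
$R\cap V_\xi$. Extenders are short: a $(\kappa,\lambda)$-extender $E$ has
$\lambda\le i_E(\kappa)$. It is \emph{$\xi$-strong} if
$V_\xi\subseteq\ult(V,E)$. An extender is applied to $R$ only when its
critical point is below $\delta(R)$.

\begin{definition}
Let $n\ge1$. A \emph{normal plus-$n$ iteration tree} on $M$ consists of a
tree ordering $<_T$, premice $M_\gamma$ with $M_0=M$, commuting elementary
embeddings $i_{\beta,\gamma}:M_\beta\to M_\gamma$ for $\beta<_T\gamma$, and a
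pair $(E_\gamma,\rho_\gamma)$ for each $\gamma$ that is not the last index.
The requirements are as follows.
\begin{enumerate}
\item The ordinals $\rho_\gamma$ increase,
$E_\gamma\in V^{M_\gamma}_{\delta(M_\gamma)}$, and $M_\gamma$ satisfies
``$E_\gamma$ is a $(\rho_\gamma+n)$-strong extender''.
\item The $<_T$-predecessor of $\gamma+1$ is the least $\alpha\le\gamma$ with
$\crit(E_\gamma)\le\rho_\alpha$. We have
$M_{\gamma+1}=\ult(M_\alpha,E_\gamma)$, and $i_{\alpha,\gamma+1}$ is the
ultrapower embedding.
\item The $<_T$-predecessors of a limit $\lambda$ are cofinal in $\lambda$,
and $M_\lambda$ is the direct limit along them.
\end{enumerate}
\end{definition}

In the \emph{full iteration game} $\IG(M,\omega_1+1)$ two players build a
normal plus-1 tree on $M$. In round $\gamma+1<\omega_1$ player $I$ chooses
$(E_\gamma,\rho_\gamma)$, and he wins at once if the resulting ultrapower is
illfounded. In a limit round $\lambda\le\omega_1$ player $II$ chooses a
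cofinal branch with wellfounded direct limit. A player who fails to move
legally loses, and $II$ wins if round $\omega_1$ is completed. (In \cite{AS}
the trees are plus-2. Allowing plus-1 trees only gives $I$ more moves.)

The game $\G^+(M)$ puts three more demands on $I$. The tree must be plus-2.
Each $M_\gamma$ must satisfy ``$\ult(V,E_\gamma)$ is closed under
$2^{\aleph_0}$-sequences''. And with each extender $I$ must name a natural
number that he has not named before. When no number is left the game stops,
and $II$ wins unless he has already lost. Thus every run of $\G^+(M)$ is
countable.

\section{Preliminaries}

Let $R$ be a premouse, and let $E\in V^R_{\delta(R)}$ be an extender of $R$
with critical point $\kappa$. Put
\[
K=V^R_\kappa,\qquad e=i^R_E\re V^R_{\kappa+1},\qquad B=e(K).
\]
The map $e$ is computed inside $R$ from $E$ and $V^R_{\kappa+1}$, so
$e,B\in R$. We use three standard facts (see \cite[\S1]{MS} or
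\cite[\S26]{K} for the theory of extenders).

\begin{itemize}
\item[(U1)] Let $R'$ be a premouse with $\kappa<\delta(R')$ and
$V^{R'}_{\kappa+1}=V^R_{\kappa+1}$. The ultrapower embedding
$i:R'\to\ult(R',E)$ is elementary and extends $e$. Every element of
$\ult(R',E)$ has the form $i(f)(a)$, where $f\in R'$ is a function with
domain $K$ and $a\in B$. This holds even if the ultrapower is illfounded; we
always identify its wellfounded part with a transitive set.

\item[(U2)] If $\varphi:R\to V_\eta$ is elementary, then $\varphi(E)$ is an
extender in $V$. It gives an elementary $j:V\to N$ with $N$ transitive and
$\crit(j)=\varphi(\kappa)$. Moreover
$\varphi(e)=j\re V_{\varphi(\kappa)+1}$, so that
\[
\varphi(e(X))=j(\varphi(X))\qquad\text{for all }X\in V^R_{\kappa+1}.
\]

\item[(U3)] If $E$ is $(\rho+1)$-strong in $R$, then
$V^R_{\rho+1}\subseteq B$.
\end{itemize}

To see (U3), work in $R$. A subset of $B$ lying in the ultrapower is
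represented by an element of $B$ and a subset of $K\times K$, so there are
only $|B|$ of them. Hence the ultrapower omits some subset of $B$, and
$\rho<e(\kappa)$.

Given a normal plus-1 tree, we write $A_\beta=V^{M_\beta}_{\rho_\beta+1}$.
The next lemma is the usual agreement between its models. It shows in
particular that (U1) applies to each ultrapower called for by the rules.

\begin{lemma}\label{agree}
If $\beta<\gamma$, then $V^{M_\gamma}_{\rho_\beta+1}=A_\beta$. If also
$\gamma<_T\xi$, then $i_{\gamma,\xi}$ is the identity on $A_\beta$.
\end{lemma}

\begin{proof}
An extender applied to a model of index $>\beta$ has critical point
$>\rho_\beta$, hence $>\rho_\beta+1$. So $i_{\gamma,\xi}$ fixes
$V^{M_\gamma}_{\rho_\beta+1}$ and each of its elements. It remains to prove
the first assertion, by induction on $\gamma$, and what we just said takes
care of limit steps. For the step from $\gamma$ to $\gamma+1$, the set $B$
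associated with $E_\gamma$ is a rank initial segment of $M_{\gamma+1}$ by
(U1), and $A_\gamma\subseteq B\subseteq M_\gamma$ by (U3). Thus
$V^{M_{\gamma+1}}_{\rho_\gamma+1}=A_\gamma$, which suffices because the
$\rho$'s increase.
\end{proof}

\section{Why player $I$ cannot win}

\begin{theorem}\label{full}
Let $M$ be a countable premouse and let $\pi:M\to V_\eta$ be elementary. Then
$I$ has no winning strategy in $\IG(M,\omega_1+1)$.
\end{theorem}

\begin{corollary}[Andretta--Steel]\label{main}
If a countable premouse $M$ embeds elementarily in some $V_\eta$, then $I$
has no winning strategy in $\G^+(M)$.
\end{corollary}

\begin{proof}
Given such a strategy, let $I$ follow it in $\IG(M,\omega_1+1)$, keeping the
natural numbers to himself. His moves are legal, and $II$ has the same moves
in the two games. So in some countable round either an ultrapower is
illfounded or $II$ fails to give a cofinal wellfounded branch. In both cases
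$I$ wins, contrary to Theorem \ref{full}.
\end{proof}

For the rest of the paper fix $M$, $\pi$ and $\eta$ as in Theorem \ref{full},
and suppose that $\Sigma$ is a winning strategy for $I$ in
$\IG(M,\omega_1+1)$. A \emph{position} is an iteration tree of countable
successor length, played according to $\Sigma$; all its models are
wellfounded. Since $\Sigma$ is winning, it gives a legal move at every
position. We write $\theta(p)$ for the index of the last model of a position
$p$, and $p|\beta$ for the initial segment of $p$ with last model $M_\beta$.
A superscript $p$, as in $M^p_\beta$ or $A^p_\beta$, indicates the tree when
necessary. We count the models and embeddings as part of a position. Each
position is hereditarily countable. Let $S$ be the set of all positions.

The idea of the proof is this. Suppose we have embedded the last model of $p$
in $V_\eta$. The next extender may be applied to any earlier model $M_\beta$,
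so we keep in reserve an embedding of each $M_\beta$ that agrees with ours on
$A_\beta$. We insist that the reserve embedding be a dead end: inside some
small model of set theory, it cannot be extended along a branch to an
embedding that has reserves of its own. Having such reserves is preserved by
direct limits, so $V$ contains a dead end as well (\S5). But a hull of this
dead end, reflected below the critical point of the next extender, supplies
exactly the reserves needed to extend one of the dead ends (\S6).

\section{The order $\C(P)$}

\begin{definition}
A \emph{realization} is a triple $(p,Q,\varphi)$ such that $p\in S$, $Q$ is a
transitive set, and $\varphi:M^p_{\theta(p)}\to Q$ is elementary for $\in$.
We put $(p,Q,\varphi)<(q,Q',\psi)$ iff $Q=Q'$, $\theta(p)<_T\theta(q)$ in the
tree $q$, $p=q|\theta(p)$, and
\[
\varphi=\psi\circ i^q_{\theta(p),\theta(q)}.
\]
\end{definition}

This is a strict partial order. Let $\ZFC^-$ be $\ZFC$ without the power set
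axiom, formulated with collection. A \emph{host} is a transitive set
$P\models\ZFC^-$ with $S\in P$.

\begin{definition}\label{cert}
By $\in$-recursion we assign to each host $P$ a set $\C(P)$ of realizations,
ordered by $<$. A realization $(p,Q,\varphi)$ belongs to $\C(P)$ iff it
belongs to $P$ and, for every $\beta<\theta(p)$, there are a host
$P_\beta\in P$ and a \emph{maximal} element $(p|\beta,Q_\beta,\varphi_\beta)$
of $\C(P_\beta)$ such that
\[
\varphi_\beta\re A^p_\beta=\varphi\re A^p_\beta .
\]
We call $P_\beta$, together with this maximal element, a \emph{witness at
$\beta$}.
\end{definition}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item Witnesses at different ordinals need not be related in any way. Being a
witness at $\beta$ depends on $\varphi$ only through $\varphi\re A^p_\beta$.
\item The clause defining $\C(P)$ uses only bounded quantifiers, rank,
satisfaction in sets, and the values $\C(P')$ for $P'\in P$. By the
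absoluteness of recursive definitions, every transitive model of $\ZFC^-$
containing $S$, whether a set or a class, computes $\C(P)$ correctly for the
hosts $P$ that belong to it.
\item In particular a host $P$ computes $\C(P')$ correctly for the hosts
$P'\in P$. So there is one formula, with parameter $S$, which expresses ``$x$
is a maximal element of $\C(P)$'' over every host $P$.
\end{enumerate}

Fix a regular $\chi$ such that $S$ and $V_\eta$ belong to $H=H_\chi$, the
collection of sets of hereditary cardinality $<\chi$. Then $H$ is a host, and
it contains every realization of the form $(p,V_\eta,\varphi)$.

\begin{lemma}\label{zorn}
$\C(H)$ has a maximal element of the form $(p,V_\eta,\varphi)$.
\end{lemma}

\begin{proof}
Let $D$ be the set of elements of $\C(H)$ with second coordinate $V_\eta$.
Comparable realizations have the same second coordinate, so it is enough to
find a maximal element of $D$. If $p_0$ is the position whose only model is
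$M$, then $(p_0,V_\eta,\pi)\in D$, as no witnesses are required. By Zorn's
lemma we need only bound a nonempty chain $L\subseteq D$ that has no largest
element.

The union of the positions occurring in $L$ is a tree $\mathcal T$ of limit
length $\lambda\le\omega_1$, played according to $\Sigma$. Their last indices
are cofinal in $\lambda$ and linearly ordered by $<_T$, so they generate a
cofinal branch $b$. The embeddings occurring in $L$ commute with the tree
embeddings. Hence they induce an elementary $\psi:M_b\to V_\eta$ on the direct
limit, with
\[
\psi\circ i_{\theta(p),b}=\varphi\qquad
\text{for all }(p,V_\eta,\varphi)\in L.
\]
So $M_b$ is wellfounded, and $b$ is a legal move for $II$. If
$\lambda=\omega_1$, this move defeats $\Sigma$. Therefore $\lambda<\omega_1$,
and $\mathcal T$ followed by $b$ is a position $q$.

The realization $(q,V_\eta,\psi)$ is above every element of $L$. To see that
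it is in $D$, let $\beta<\lambda$ and choose $(p,V_\eta,\varphi)\in L$ with
$\beta<\theta(p)$. By Lemma \ref{agree}, $i_{\theta(p),b}$ is the identity on
$A_\beta$, so $\psi\re A_\beta=\varphi\re A_\beta$. Thus a witness at $\beta$
for $(p,V_\eta,\varphi)$ is also one for $(q,V_\eta,\psi)$.
\end{proof}

\section{The reflection}

Fix a maximal element $x=(p,V_\eta,\varphi)$ of $\C(H)$. We derive a
contradiction from the next move of $\Sigma$.

Let $\theta=\theta(p)$, let $(E,\rho)=(E_\theta,\rho_\theta)$ be the move of
$\Sigma$ at $p$, and let $\kappa=\crit(E)$. Define $K$, $e$ and $B$ from
$M_\theta$ and $E$ as in \S3, and put $A=V^{M_\theta}_{\rho+1}$. By Lemma
\ref{agree} and (U3),
\[
A_\beta\subseteq A\quad(\beta<\theta)\qquad\text{and}\qquad A\subseteq B.
\]
Let $\kappa^*=\varphi(\kappa)$ and $\rho^*=\varphi(\rho)$, so that
$\kappa^*\le\rho^*$. Let $j:V\to N$ be the ultrapower embedding given by
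$\varphi(E)$. Its critical point $\kappa^*$ is inaccessible. So $S$ and all
hereditarily countable sets belong to $V_{\kappa^*}$ and are fixed by $j$.

\bigskip\noindent
$\bullet$ \textbf{The hull.}

\noindent
Take $Y\prec H$ of cardinality $|V_{\rho^*}|$ with
$V_{\rho^*}\cup\{x\}\subseteq Y$. Let $c:Y\to\bar P$ be the transitive
collapse. It fixes every subset of $V_{\rho^*}$ that belongs to $Y$, in
particular $S$ and $p$. So $\bar P$ is a host and, by Remark 3,
\[
\bar x=c(x)=(p,\bar Q,\bar\varphi)
\quad\text{is a maximal element of }\C(\bar P).
\]
For $a\in A$ we have $\varphi(a)\in Y$ and $\varphi(a)\subseteq V_{\rho^*}$,
so $\bar\varphi(a)=c(\varphi(a))=\varphi(a)$. Thus
$\bar\varphi\re A=\varphi\re A$.

Applying $\varphi$ to the inclusion $A\subseteq e(K)$ and using (U2), we get
$V_{\rho^*+1}\subseteq j(V_{\kappa^*})$. Now $j(V_{\kappa^*})$ is a
transitive model of $\ZFC$. As it contains every subset of $V_{\rho^*}$, it
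contains every binary relation on $V_{\rho^*}$, and hence, by Mostowski
collapse, every transitive set of cardinality $|V_{\rho^*}|$. So
$\bar P\in j(V_{\kappa^*})$.

\bigskip\noindent
$\bullet$ \textbf{Moving below the critical point.}

\noindent
Let $\sigma=\varphi\re V^{M_\theta}_{\kappa+1}$.

\begin{claim}\label{reflect}
There are a host $P'\in V_{\kappa^*}$, a maximal element
$x'=(p,Q',\varphi')$ of $\C(P')$, and a function $g:B\to V_{\kappa^*}$ such
that
\begin{itemize}
\item[(a)] $g(a)=\varphi'(a)$ for all $a\in A$;
\item[(b)] for all $n\ge1$, all $X\subseteq K^n$ in $M_\theta$, and all
$a_1,\dots,a_n\in B$,
\[
(a_1,\dots,a_n)\in e(X)\iff(g(a_1),\dots,g(a_n))\in\sigma(X).
\]
\end{itemize}
\end{claim}

\begin{proof}
All parameters of this statement other than $V_{\kappa^*}$ and $\sigma$ are
fixed by $j$. So it suffices to prove it in $N$, with $j(V_{\kappa^*})$ and
$j(\sigma)$ in their place. For $P'$ and $x'$ we take $\bar P$ and $\bar x$.
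By Remark 2, $N$ sees that $\bar x$ is maximal in $\C(\bar P)$.

It remains to find $g$. The function $\varphi\re B$ maps $B$ into
$\varphi(B)=j(V_{\kappa^*})$. It satisfies (a) because
$\bar\varphi\re A=\varphi\re A$. It satisfies (b) because $\varphi$ is
elementary and, by (U2),
\[
j(\sigma)(X)=j(\sigma(X))=\varphi(e(X)).
\]
This function may not belong to $N$. But fix an enumeration
$\langle b_k\mid k<\omega\rangle$ of $B$; being hereditarily countable, it is
in $N$. Consider the tree of all functions
$\{b_k\mid k<m\}\to j(V_{\kappa^*})$, for $m<\omega$, that satisfy those
instances of (a) and (b) whose arguments lie in their domain. This tree
belongs to $N$, and $\varphi\re B$ gives an infinite branch through it. By
the absoluteness of wellfoundedness it has an infinite branch in $N$. The
union of that branch is the required $g$.
\end{proof}

Fix $P'$, $x'$ and $g$ as in Claim \ref{reflect}. Since $g$ is a countable
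subset of $V_{\kappa^*}$, it belongs to $V_{\kappa^*}$.

\bigskip\noindent
$\bullet$ \textbf{Extending a maximal element.}

\noindent
Let $\alpha\le\theta$ be least with $\kappa\le\rho_\alpha$, so that $E$ is to
be applied to $M_\alpha$. If $\alpha<\theta$, let $P_\alpha$ and
$x_\alpha=(p|\alpha,Q_\alpha,\varphi_\alpha)$ be a witness at $\alpha$ for
$x$. If $\alpha=\theta$, use the same notation for $P_\alpha=H$ and
$x_\alpha=x$. In either case $x_\alpha$ is maximal in $\C(P_\alpha)$. As
$\kappa\le\rho_\alpha$, we have
$V^{M_\alpha}_{\kappa+1}=V^{M_\theta}_{\kappa+1}$, and $\varphi_\alpha$
extends $\sigma$. In particular $V_{\kappa^*}=\varphi_\alpha(K)\in P_\alpha$.
Since $P_\alpha$ is transitive, it follows that
\[
P'\in P_\alpha\qquad\text{and}\qquad g\in P_\alpha .
\]

Let $i:M_\alpha\to\ult(M_\alpha,E)$ be the ultrapower embedding. Using (U1),
define $\psi:\ult(M_\alpha,E)\to Q_\alpha$ by
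\[
\psi\big(i(f)(a)\big)=\varphi_\alpha(f)\big(g(a)\big),
\]
for $f\in M_\alpha$ with domain $K$ and $a\in B$. To check that $\psi$ is
well defined and elementary, take a formula $\Phi$ and such functions
$f_1,\dots,f_n$, and let
\[
X=\{(u_1,\dots,u_n)\in K^n\mid
M_\alpha\models\Phi(f_1(u_1),\dots,f_n(u_n))\}.
\]
Then $X\in V^{M_\alpha}_{\kappa+1}$, so $i(X)=e(X)$ and
$\varphi_\alpha(X)=\sigma(X)$. By the elementarity of $i$, clause (b), and
the elementarity of $\varphi_\alpha$,
\begin{align*}
&\ult(M_\alpha,E)\models\Phi\big(i(f_1)(a_1),\dots,i(f_n)(a_n)\big)\\
&\qquad\iff(a_1,\dots,a_n)\in e(X)\\
&\qquad\iff(g(a_1),\dots,g(a_n))\in\varphi_\alpha(X)\\
&\qquad\iff Q_\alpha\models
\Phi\big(\varphi_\alpha(f_1)(g(a_1)),\dots,\varphi_\alpha(f_n)(g(a_n))\big),
\end{align*}
as required. Taking $f$ to be constant, and then to be the identity on $K$,
we get
\[
\psi\circ i=\varphi_\alpha\qquad\text{and}\qquad\psi\re B=g.
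\]

Since it embeds in $Q_\alpha$, the ultrapower is wellfounded. So the move
$(E,\rho)$ extends $p$ to a position $q$, in which $\alpha<_T\theta+1$, and
\[
y=(q,Q_\alpha,\psi)
\]
is a realization with $x_\alpha<y$. We check that $y\in\C(P_\alpha)$. First,
$y\in P_\alpha$, because $\psi$ is defined from $q$, $\varphi_\alpha$ and
$g$, all of which are in $P_\alpha$. Next, by (a),
\[
\psi\re A=g\re A=\varphi'\re A.
\]
As $A=A^q_\theta$ and $p=q|\theta$, the host $P'\in P_\alpha$ and its maximal
element $x'$ form a witness at $\theta$ for $y$. Finally let $\beta<\theta$.
Since $x'\in\C(P')$, it has a witness at $\beta$, whose host belongs to $P'$
and hence to $P_\alpha$. As $A_\beta\subseteq A$, this is also a witness at
$\beta$ for $y$.

Thus $y\in\C(P_\alpha)$ and $x_\alpha<y$, which contradicts the maximality of
$x_\alpha$. This proves Theorem \ref{full}, and with it Corollary
\ref{main}.\qed

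\end{document}
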